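# Tight bounds for adaptive sparse recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known adaptive sparse recovery algorithms spend about $\log\log n$ measurements on each large coordinate. We show that this cost can be shared among coordinates. For every $0<p\le2$ and every fixed $\gamma>0$, $(1+\varepsilon)$-approximate $\ell_p/\ell_p$ recovery needs only $O(k/\varepsilon^{p/2}+\log^\gamma n)$ adaptive measurements. For $p=2$ we determine the complexity up to a constant factor for all $k$ and $\varepsilon$, provided $n\ge Ck/\varepsilon^2$.

## 1. Introduction

Let $x_{-k}$ be $x\in\mathbb R^n$ with its $k$ largest-magnitude entries set to zero. Let $m_p(n,k,\varepsilon)$ be the least number of adaptively chosen real linear measurements from which a randomized algorithm can, for every $x$, output $\hat x$ such that
$$\|x-\hat x\|_p\le(1+\varepsilon)\|x_{-k}\|_p$$
with probability at least $2/3$.

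Throughout, $0<p\le2$, $0<\varepsilon\le1$, $n\ge16$ and $L=\log\log n$. The symbol $\log$ has base 2. Constants may depend on $p$.

### Previous results

* **Upper bounds for $p<2$.** The main theorem of Nakos, Shi, Woodruff and Zhang [NSWZ] is $m_p=O(k\varepsilon^{-p/2}\log\log n\cdot\operatorname{polylog}(1/\varepsilon))$.
* **Upper bounds for $p=2$.** Indyk, Price and Woodruff [IPW] proved $O((k/\varepsilon)\log\log(\varepsilon n/k))$. [NSWZ] gives $O(k\log\log(n/k)+(k/\varepsilon)\log\log(1/\varepsilon))$.
* **Lower bounds.** For $p=2$ the best bound is $\Omega(k/\varepsilon+\log\log n)$ [ACD, PW13]. For $p<2$ it is $\Omega(k\varepsilon^{-p/2}/\log^2(k/\varepsilon))$ [NSWZ], with one logarithm fewer for $p=1$ [PW13].

Kamath and Price [KP] obtained nearly matching bounds for a constant number of rounds. With unrestricted adaptivity, the gap between $k+\log\log n$ and $k\log\log n$ has, to my knowledge, remained open. The factor $\log\log n$ also persists in later work on adaptive approximation [KW].

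### New results

For real $k\ge1$, let $R(k)$ be the least $R\ge1$ such that
$$R\,\log(2k)\,\log(2\min\{k,R\})\ge L,\tag{1}$$
and put $T(k)=kR(k)$. Explicitly,
$$T(k)=\Theta\left(k+\frac{kL}{\log(2k)\,\log\min\{2k,\;2+L/\log(2k)\}}\right).$$
In particular, $T(k)\le k(1+L/\log(2k))=O_\gamma(k+\log^\gamma n)$ for every $\gamma>0$.

**Theorem 1.** For every $\lambda\in[\sqrt\varepsilon,1]$,
$$m_p(n,k,\varepsilon)=O\big(k\lambda^{2-p}/\varepsilon+T(k/\lambda^p)\big).$$
Taking $\lambda=\sqrt\varepsilon$ gives
$$m_p(n,k,\varepsilon)=O\big(T(k/\varepsilon^{p/2})\big)=O_\gamma\big(k/\varepsilon^{p/2}+\log^\gamma n\big).$$
Taking $\lambda=1$ gives $O(k/\varepsilon+T(k))$, with a $k$-sparse output.

**Theorem 2.** Suppose $n\ge1001k\varepsilon^{-1-p/2}$, and either $p>1/2$ or $k\ge1/\varepsilon$. Then $m_p(n,k,\varepsilon)=\Omega(k/\varepsilon^{p/2})$.

**Theorem 3.** If $n\ge1001k/\varepsilon^2$, then $m_2(n,k,\varepsilon)=\Theta(k/\varepsilon+T(k))$.

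Theorem 1 always removes the $\operatorname{polylog}(1/\varepsilon)$ factor from the main theorem of [NSWZ]. It also removes the $\log\log n$ factor once $k/\varepsilon^{p/2}\ge\log^\gamma n$, and it is then optimal under the hypotheses of Theorem 2.

Theorem 3 shows that neither previous bound for $p=2$ is the truth. For constant $\varepsilon$, the complexity is $\Theta(k\log\log n/\log^2(2k))$ when $k\le(\log\log n)^{O(1)}$, and $\Theta(k)$ when $k\ge(\log n)^{\Omega(1)}$.

We optimize only the number of measurements, and our algorithms use more than the $O(\log\log n)$ rounds of [NSWZ]. For $p<2$ we do not claim tightness when $k/\varepsilon^{p/2}=(\log n)^{o(1)}$.

### Ideas and credit

The search in [IPW] locates one large coordinate in stages of rapidly increasing precision. We put searches that are at different stages into the same measurement, with very different weights, as in superposition coding [Cov]. An advanced search initially hides the others. One stage later, its contribution is known accurately enough to be subtracted retroactively. A pipeline absorbs the resulting delays.

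Our reduction from sparse recovery uses the geometric iteration of [IPW] and the universe reduction of [NSWZ]. It also uses the idea from [PW11] of paying for missed large entries by finding smaller ones. The lower bounds start from the Gaussian instances of [ACD, PW13].

### Two elementary facts

The function $R$ is nonincreasing. Also $R(k/2^r)\le(1+r)^2R(k)$ for $0\le r\le\log k$, because replacing $k$ by $k/2^r$ shrinks each logarithm in (1) by a factor of at most $1+r$. Hence
$$T(k')=O(T(k))\ \text{ if } k'=O(k),\qquad \sum_{0\le r\le\log k}T(k/2^r)=O(T(k)).\tag{2}$$

The *leader* of a nonempty set $U$ of coordinates of a vector $u$ is its largest-magnitude coordinate $i$, with ties broken by index. We have
$$\Big(\sum_{a\in U\setminus\{i\}}u_a^2\Big)^2\le\sum_{a\in U}u_a^2\big(\|u_U\|_2^2-u_a^2\big)=\sum_{a\ne b\in U}u_a^2u_b^2.\tag{3}$$
We combine this with the bound $\mathbb E(\sum_a\sigma_ac_a)^4\le3\|c\|_2^4$ for independent random signs $\sigma_a$.

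## 2. Locating many coordinates at once

Fix $\delta=10^{-3}$. Let $D_1$ be a sufficiently large integer constant, and put $\kappa=D_1^{-9}$. An index $i$ *dominates* $z$ if $z_i\neq0$ and $\|z-z_ie_i\|_2\le\kappa|z_i|$.

**Proposition 4.** Let $z^1,\dots,z^K\in\mathbb R^n$ be arbitrary. With $O(T(K))$ adaptive linear measurements of $(z^1,\dots,z^K)$, one can output at most one index per vector so that the following holds. For each $j$, if an index dominates $z^j$, it is output with probability at least $1-\delta$.

We call each vector a *job*. Set
$$P=\lfloor\min\{R(K),\sqrt K\}\rfloor,\qquad h=\lfloor\log(2\sqrt K)\rfloor,$$
$$D_{s+1}=D_s^{8\min\{s,P\}},\qquad d_s=280\min\{s,P\}\qquad(s\ge1).$$

### 2.1 Random cells

Do the following independently for each job $z$.

Measure $\nu=|\langle g,z\rangle|$ with $g$ standard Gaussian, and discard the job if $\nu=0$. Otherwise put $u_i=\sigma_iz_i/\nu$ with independent random signs $\sigma_i$. We can now measure linear functionals of $u$. Note that $1/\|u\|_2$ is distributed as $|N(0,1)|$.

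Give each coordinate $i$ independent uniform *labels*
$$\theta_{s,l}(i)\in\{1/D_s,2/D_s,\dots,1\}\qquad(s\ge1,\ 1\le l\le d_s),$$
and put $\theta_{s,0}(i)=1$. A *stage-$s$ cell* is the set of coordinates having prescribed labels in stages $1,\dots,s-1$. The only stage-1 cell is $[n]$. For a stage-$s$ cell $U$, define
$$q_{s,l}(U)=\sum_{i\in U}u_i\theta_{s,l}(i)\qquad(0\le l\le d_s).$$

The job is *$s$-good* if both of the following hold.

* **(G1)** $|q_{r,l}(U)|\le D_s$ for all $r<s$, all $l$, and all stage-$r$ cells $U$.
* **(G2)** $|q_{s,l}(U)-u_i\theta_{s,l}(i)|\le D_s^{-8}$ for all $l$ and all nonempty stage-$s$ cells $U$, where $i$ is the leader of $U$.

These conditions concern all cells, so they also control a search that has taken a wrong turn.

**Lemma 5.** For $s\ge2$, each job fails to be $s$-good with probability at most $\gamma_s:=2D_s^{-1/2}$. The same holds for $s=1$ if the job has a dominating index.

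*Proof.* Except with probability $D_s^{-1/2}$, we have $\|u\|_2^2\le D_s$. Condition on such a value of $\nu$.

For each pair $(r,l)$ we have $\mathbb E\sum_Uq_{r,l}(U)^2\le D_s$. So (G1) fails with probability $O(s^2/D_s)$.

Let $s\ge2$. Two distinct coordinates share a stage-$s$ cell with probability at most $D_{s-1}^{-d_{s-1}}=D_s^{-35}$. By (3), for each $l$, the fourth powers of the errors in (G2) have expected sum over all cells at most $3D_s^2D_s^{-35}$. So (G2) fails with probability $O(s/D_s)$.

For $s=1$ and a dominated job, each error in (G2) has second moment at most $\kappa^2D_1=D_1^{-17}$. So (G2) fails with probability $O(1/D_1)$. The lemma follows because $D_1$ is large. ∎

### 2.2 The algorithm

A job enters stage $s$ with a current stage-$s$ cell $U$. It makes a *value query* for $q_{s,0}(U)$ and later receives an estimate $\hat q_s$.

If $|\hat q_s|<1/D_s$, the job *dies* and enters no further stage. Otherwise it makes *label queries* and receives labels $\hat\theta_{s,1},\dots,\hat\theta_{s,d_s}$. These select its next cell inside $U$.

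Each value query also receives a later, *refined* answer $\tilde q_s$, which is used only for cancellation.

Stages are executed in consecutive *epochs*. An epoch consists of $P$ *groups* of $h$ consecutive stages each, and it runs in time slots $1,\dots,K+P2^h$. For the $a$-th stage of group $b$, where $1\le a\le h$ and $1\le b\le P$, job $j$ makes its value query in slot
$$t=j+b2^h-2^{h-a+1}.$$
This query is *due* in slot $t+2^{h-a}-1$, which precedes the job's next value query. In each slot, each stage has at most one new query and at most one due query.

A slot has four steps. In the formulas, a term indexed by a stage refers to the job taking part in that measurement at that stage, and to the cell it queried. Terms of absent jobs are zero.

1. For each group, make one measurement $y=\sum_sD_s^7q_{s,0}$, summing over that group's new value queries.
2. Answer each due query. If it has stage $s$ and took part in the measurement $y$, set
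$$\hat q_s=D_s^{-7}\Big(y-\sum_{r>s}D_r^7\tilde q_r\Big).$$
3. For each query just answered, if its job dies or its stage is the last of its group, measure $q_{s,0}(U)$ separately and call the result $\tilde q_s$. Otherwise $\tilde q_s$ is defined to be the same job's next estimate $\hat q_{s+1}$.
4. For each $l\le280P$, make one measurement $\sum_sD_s^4q_{s,l}$. The sum is over the surviving jobs just answered, in all groups, that have $d_s\ge l$. Decode from the highest stage down. At stage $s$, choose the label $\hat\theta_{s,l}$ for which $D_s^4\hat q_s\hat\theta_{s,l}$ is closest to the remaining value, and subtract that quantity.

Step 2 uses only available information. Indeed, consider queries at positions $a<a'$ of one group, both made in slot $t$. If $a'=h$, the refined answer at position $a'$ is known in slot $t$. Otherwise it is known in slot $t+2^{h-a'}+2^{h-a'-1}-1$. Both precede slot $t+2^{h-a}-1$.

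Stop after the first epoch whose last stage $s$ satisfies $D_{s+1}\ge n$. A surviving job whose final cell is a singleton outputs that index.

**Cost.** An epoch has at most $3K$ slots, each with $O(P)$ measurements in steps 1 and 4. Step 3 costs at most one measurement per job and group. So an epoch costs $O(KP)$.

Since $P+\lceil L/\log(8P)\rceil$ stages suffice and an epoch has $Ph$ stages, the total cost is
$$O\Big(KP+\frac{KL}{h\log(2P)}\Big)=O(KR(K)),$$
where the last step uses (1).

### 2.3 Correctness

Call $(j,s)$ *correct* if job $j$ does not reach stage $s$, or if both of the following hold:

* $|\hat q_s-q_{s,0}(U)|\le D_s^{-5}$;
* if the job survives this stage, then $U$ is nonempty and the decoded labels are those of its leader.

A *stage-$r$ partner* of $(j,s)$ is a job scheduled at stage $r$ in the value measurement or the label measurements of $(j,s)$. The schedule is fixed in advance, and there are at most two partners for each $r$.

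**Claim.** The pair $(j,s)$ is correct if

1. job $j$ and its partners at stages below $s$ are $s$-good; and
2. for each $r>s$, each stage-$r$ partner $j'$ is $r$-good and $(r+1)$-good, and $(j',r)$ and $(j',r+1)$ are correct.

*Proof.* By (G1), the lower stages contribute at most $\sum_{r<s}D_r^7D_s\le D_s^2/8$ in absolute value to each relevant measurement.

Consider a higher-stage participant in the value measurement. Its refined answer is either exact or equal to $\hat q_{r+1}$. In the second case, correctness at stage $r$ shows that its cells at stages $r$ and $r+1$ have the same leader. Hence
$$|\tilde q_r-q_{r,0}|\le D_{r+1}^{-5}+D_{r+1}^{-8}+D_r^{-8}\le2D_r^{-8}.$$
It follows that
$$|\hat q_s-q_{s,0}|\le D_s^{-7}\Big(D_s^2/8+\sum_{r>s}2/D_r\Big)\le D_s^{-5}.$$

If job $j$ survives, then $|\hat q_s|\ge1/D_s$, so its cell is nonempty. In a label measurement, each participant at a stage $r\ge s$, with leader $i$, satisfies
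$$|q_{r,l}-\hat q_r\theta_{r,l}(i)|\le2D_r^{-8}+D_r^{-5}\le2D_r^{-5}.$$
The higher stages are decoded correctly by assumption. After they are subtracted, the remaining value is within
$$D_s^2/8+\sum_{r\ge s}2/D_r<D_s^2/2$$
of the true candidate at stage $s$. Distinct candidates differ by at least $D_s^4|\hat q_s|/D_s\ge D_s^2$. So the decoded labels are correct. ∎

For $s\ge2$, let $\pi_s=\max_j\Pr[(j,s)\text{ is not correct}]$. Define $\pi_1$ in the same way, using only dominated jobs. The claim and a union bound give
$$\pi_s\le2s\gamma_s+4\sum_{r>s}(\gamma_r+\pi_r).$$
We have $\pi_s=0$ beyond the last stage, and $D_{s+1}\ge D_s^8$. Downward induction therefore gives $\pi_s\le D_s^{-1/3}$.

Now let $i$ dominate job $j$. With probability $1-O(D_1^{-1/3})$, the job is good and correct at every stage, and $|u_i|\ge\|u\|_2/2\ge2/D_1$. Then, by induction, $i$ leads every current cell and $|\hat q_s|\ge2/D_1-2D_s^{-5}\ge1/D_s$. So the job never dies.

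After the last stage $s$, another index shares all the labels of $i$ with probability at most $nD_{s+1}^{-35}\le D_1^{-34}$. Taking $D_1$ large proves Proposition 4. ∎

## 3. Proof of Theorem 1

For $\tau>0$ put
$$\phi_x(\tau)=\sum_i\min\{1,x_i^2/\tau^2\}.$$
Hash the coordinates independently and uniformly into $B$ buckets. If $|x_i|\ge\tau$, then, conditionally on the bucket of $i$,
$$\Pr[i\text{ does not dominate its bucket}]\le\frac{\phi_x(\tau)}{\kappa^2B}.\tag{4}$$
This is Markov's inequality for the sum of $\min\{1,x_a^2/(\kappa\tau)^2\}$ over the other members $a$ of the bucket.

In the next two lemmas, $\tau$ is used only in the analysis.

**Lemma 6.** With $O(T(K))$ measurements one can find a set $S$ of size $O(K)$ with the following property. For every fixed $\tau$ with $\phi_x(\tau)\le K$ and every fixed $F\subseteq[n]$, with probability at least $0.99$,
$$\|x_{F\setminus S}\|_2^2\le2|F|\tau^2.$$

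*Proof.* We may assume that $K$ is a power of two. Start with $S=\emptyset$. In iteration $r=0,\dots,\log K$, hash the coordinates outside $S$ into $\lceil2^{1-r}K/(\delta\kappa^2)\rceil$ buckets. Apply Proposition 4 to the buckets and add its outputs to $S$. By (2), the total cost is $O(T(K))$.

Let $M_r$ be the set of $i$ with $x_i^2\ge2^r\tau^2$ that are outside $S$ after iteration $r$. Any $i$ not found in iterations $0,\dots,r-1$ satisfies
$$\min\{2^r,x_i^2/\tau^2\}\le\min\{1,x_i^2/\tau^2\}+\sum_{t<r}2^t\mathbf 1[i\in M_t].\tag{5}$$

Call iteration $r$ *safe* if $\sum_{t<r}2^t|M_t|\le K$. In that case all earlier iterations are safe, and by (5) the remaining vector has $\phi(2^{r/2}\tau)\le2^{1-r}K$. So (4) and Proposition 4 give, by induction,
$$\Pr[r\text{ is safe and }i\in M_r]\le(2\delta)^{r+1}.$$
Thus, for any fixed set $G$, the variable $W_G=\sum_{r\text{ safe}}2^r|M_r\cap G|$ has mean at most $4\delta|G|$.

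Apply this to $F$ and to $G=\{i:|x_i|\ge\tau\}$, which has at most $K$ elements. With probability at least $1-8\delta$, we have $W_F\le|F|$ and $W_G<K$. The second inequality implies that all iterations are safe and that $M_{\log K}=\emptyset$. Now sum (5), with $r=\log K$, over $F\setminus S$. ∎

Write $E=\|x_{-k}\|_p^p$.

**Lemma 7.** Let $K\ge k\varepsilon^{-p/2}$. With $O(K+T(k))$ measurements one can find $x_S$ with $|S|\le k$ and the following property. For every fixed $\tau$ with $\phi_x(\tau)\le K$, with probability at least $0.9$,
$$\|x-x_S\|_p^p\le(1+\varepsilon)E+12k\tau^p.$$

*Proof.* Hash into $N=\lceil CK^2/\varepsilon^4\rceil$ buckets, with $C$ a large constant. Let $y_b$ be the randomly signed sum of bucket $b$. Let $\mu_b$ be the magnitude of its leader, or zero if it is empty. With probability at least $0.95$, all of the following hold.

* (a) The at most $2K$ coordinates that are among the top $k$, or exceed $\tau$ in magnitude, lie in distinct buckets.
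* (b) In each bucket, the non-leaders have $\ell_2$ norm at most $\varepsilon\tau/8$ and signed sum at most $\varepsilon\tau/8$ in magnitude.
* (c) $\phi_y(\tau)\le100K$.

Part (a) is a union bound. For (b), apply (3) to the vector $(\min\{|x_i|,\tau\})_i$, whose squared norm is at most $K\tau^2$. On the event (a), this truncation does not change the non-leaders. So, restricted to (a), the fourth powers of the quantities in (b) have expected sum at most $4K^2\tau^4/N$. Part (c) follows from $\mathbb E\phi_y(\tau)\le\phi_x(\tau)$.

Apply Lemma 6 to $y\in\mathbb R^N$ with parameter $100K$, obtaining a set $S_1$. This costs $O(K)$, because $N\le(2K)^{O(1)}$. Measure $y$ on $S_1$. Let $\mathcal B$ index the $k$ largest of these entries in magnitude, or all of them if there are fewer. Let $\mathcal B^*$ be the set of buckets containing the top $k$ coordinates of $x$.

By Lemma 6 and (b), $\sum_{b\in\mathcal B^*\setminus S_1}\mu_b^2\le6k\tau^2$. Since $t^p\le1+t^2$ for $t\ge0$, these buckets have $\sum\mu_b^p\le7k\tau^p$.

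The buckets $b\in(\mathcal B^*\cap S_1)\setminus\mathcal B$ can be matched to distinct $b'\in\mathcal B\setminus\mathcal B^*$ with $|y_b|\le|y_{b'}|$. For each such pair, $\mu_b\le\mu_{b'}+\varepsilon\tau/4$. Considering the cases $\mu_{b'}\le\tau$ and $\mu_{b'}>\tau$ gives $\mu_b^p\le(1+\varepsilon)\mu_{b'}^p+2\tau^p$. Also $\sum_{b'\notin\mathcal B^*}\mu_{b'}^p\le E$. Altogether,
$$\sum_{b\in\mathcal B}\mu_b^p\ge\|x\|_p^p-(1+\varepsilon)E-9k\tau^p.$$

By (b), the restriction $x'$ of $x$ to the buckets in $\mathcal B$ has $\phi_{x'}(\tau)\le2k$. Apply Lemma 6 to $x'$ with parameter $2k$. Taking $F$ to be the set of leaders shows that the missed leaders have total $p$-th power at most $3k\tau^p$. Measure the returned coordinates and keep the $k$ largest in magnitude. The total failure probability is at most $0.07$. ∎

*Proof of Theorem 1.* Put $C_1=1600/(\delta\kappa^2)$ and $K=\lceil C_1k\lambda^{2-p}/\varepsilon\rceil$, so that $K\ge C_1k\varepsilon^{-p/2}$. The algorithm has two phases.

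1. Run Lemma 7 with parameter $K$, obtaining $S$.
2. For each power of two $a\in(\lambda/2,1]$, hash independently into $B_a=\lceil K/(\delta\kappa^2a^2)\rceil$ buckets and retain the first $K_a=\lceil C_1ka^{-p}\rceil\le B_a$. Apply Proposition 4 to all $O(k/\lambda^p)$ retained buckets together.

Measure $x$ on all coordinates found, and output this restriction of $x$. The number of measurements is as claimed.

If $x$ has at most $K$ nonzero entries, Lemma 7 applies to every $\tau>0$. Letting $\tau\downarrow0$ bounds the $p$-th power of the error by $(1+\varepsilon)E$.

Otherwise choose $\tau$ with $\phi_x(\tau)=K$. If $k\tau^p\le\varepsilon E$, Lemma 7 gives the bound $(1+13\varepsilon)E$. For $\lambda=1$ this inequality always holds, since $K\le k+E/\tau^p$. Phase 2 can then be omitted, and the output is $k$-sparse.

It remains to treat the case $E<k\tau^p/\varepsilon$. Condition on $S$. The coordinates outside the top $k$ with $|x_i|<\lambda\tau$ contribute at most $\lambda^{2-p}E/\tau^p\le K/4$ to $\phi_x(\tau)$. The top $k$ coordinates and those in $S$ contribute at most $2k\le K/4$.

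Let $G=\{i\notin S:|x_i|\ge\lambda\tau\}$. For $i\in G$, let $a_i$ be the largest scale in phase 2 with $a_i\tau\le|x_i|$. Since $G$ contributes at least $K/2$ to $\phi_x(\tau)$, we have $\sum_{i\in G}a_i^2\ge K/8$.

Call $i\in G$ *sampled* if it lies in a retained bucket at scale $a_i$. These events are independent. The variable $X=\sum_{i\text{ sampled}}a_i^p$ satisfies
$$\mathbb EX\ge\frac{C_1k\delta\kappa^2}{2K}\sum_{i\in G}a_i^2\ge100k,\qquad\operatorname{Var}X\le\mathbb EX.$$

Since $\phi_x(a\tau)\le K/a^2$, (4) and Proposition 4 show that a sampled coordinate is missed with conditional probability at most $2\delta$. By the inequalities of Chebyshev and Markov, with probability at least $1-0.04-8\delta$ we have $X\ge\mathbb EX/2$, and the missed part of $X$ is at most $\mathbb EX/4$.

On this event, phase 2 reduces the $p$-th power of the error by at least $25k\tau^p$. This pays for the additive term in Lemma 7. Rescaling $\varepsilon$ by a constant completes the proof. ∎

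## 4. Proof of Theorem 2

Both lower bounds use an input $x=\text{signal}+w$ with $w$ standard Gaussian. Unused coordinates are zero and are ignored. By averaging, we may assume that the algorithm is deterministic. By Gram–Schmidt, we may assume that its measurement vectors $a_1,\dots,a_m$ are orthonormal. Write $Y_t=\langle a_t,x\rangle$.

Rotational invariance gives two standard facts. Given the signal, the variables $g_t=\langle a_t,w\rangle$ are independent $N(0,1)$. Given the signal and $Y$, the vector $w$ is Gaussian with mean $\alpha=\sum_tg_ta_t$ and covariance $I-\Pi$, where $\Pi=\sum_ta_ta_t^{\mathsf T}$.

Put $K=k\varepsilon^{-p/2}$, $M=\lceil1000\varepsilon^{-1-p/2}\rceil$, $n_0=kM$ and $B=C_*/\sqrt\varepsilon$. Here $C_*$ is a large constant, and the constants $c,C$ below do not depend on it.

Take $k$ blocks of $M$ coordinates. Independently in each block $j$, choose a uniform position $i_j$, and with probability $0.9$ add a spike of size $B$ there. Let $U$ be the set of coordinates without a spike. Suppose that $m\le K/C_*^2$.

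**Step 1: little of the noise can be removed.** Let $f_i=|w_i-\hat x_i|^p-|w_i|^p$. We show that, with probability at least $0.9$,
$$\|w\|_p^p\le Cn_0\qquad\text{and}\qquad\sum_{i\in U}f_i\ge-CK.\tag{6}$$
The first bound is Markov's inequality. For the second, condition on the signal and on $Y$. Call $i\in U$ *regular* if $\Pi_{ii}\le1/2$ and $|\alpha_i|\le1$.

For an irregular $i$ we have $f_i\ge-|w_i|^p$, and conditionally
$$\mathbb E|w_i|^p\le2+\alpha_i^2\le4\Pi_{ii}+3\alpha_i^2.$$
Since $\operatorname{tr}\Pi=\mathbb E\|\alpha\|_2^2=m$, the irregular coordinates contribute at least $-Cm$ with probability $0.99$.

Let $\psi(t)=\min\{t^2,|t|^p\}$. Let $\chi=0$ if $p>1/2$, and $\chi=1$ otherwise. For a regular $i$, conditionally,
$$\mathbb Ef_i\ge c\psi(\hat x_i)-C\alpha_i^2,\qquad\operatorname{Var}f_i\le C(\psi(\hat x_i)+\chi).\tag{7}$$

To prove the first inequality, let $g\sim N(0,v)$ with $v\in[1/2,1]$. The function $t\mapsto\mathbb E|g+t|^p-\mathbb E|g|^p$ is smooth, even and increasing in $|t|$. It has positive second derivative at zero and is asymptotic to $|t|^p$. So it is $\Theta(\psi(t))$. Now use $\psi(t)\le4\psi(t-\alpha_i)+4\psi(\alpha_i)$.

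For the second, $\big||w_i-t|^p-|t|^p\big|$ is at most $|w_i|^p$ if $p\le1$, and at most $p|w_i|(|w_i|+|t|)^{p-1}$ if $p>1$. Hence $\operatorname{Var}f_i\le C(1+|\hat x_i|^p)$. This suffices unless $p>1/2$ and $|\hat x_i|\le1$. In that case, integrating the derivative gives
$$\mathbb Ef_i^2\le p^2\hat x_i^2\sup_{|t|\le1}\mathbb E|w_i-t|^{2p-2}\le C\hat x_i^2.$$

The conditional correlation matrix of the regular $w_i$ has operator norm at most 2. By the Schur product theorem, so do all its positive integer entrywise powers. Expanding each $f_i$ in Hermite polynomials therefore gives $\operatorname{Var}\sum f_i\le2\sum\operatorname{Var}f_i$, with sums over regular $i$.

Put $\Psi=\sum_{i\text{ regular}}\psi(\hat x_i)$. By (7) and Chebyshev's inequality, with probability $0.99$,
$$\sum_{i\text{ regular}}f_i\ge c\Psi-C\|\alpha\|_2^2-C\sqrt{\Psi+\chi n_0}\ge-C'\big(\|\alpha\|_2^2+1+\chi\sqrt{n_0}\big).$$
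We have $\|\alpha\|_2^2\le100m$ with probability $0.99$. If $\chi=1$, then $k\ge1/\varepsilon$, so $n_0\le1001K^2$. This proves (6).

**Step 2: many spikes are missed.** Let $Q=\{i:|\hat x_i|\ge B/2\}$. Put $Q'=Q$ if $|Q|\le n_0/200$, and $Q'=\emptyset$ otherwise.

Let $P_j^0$ and $P_j^1$ be the laws of $(i_j,Y)$ given that spike $j$ is absent and present, respectively. Under $P_j^0$, the position $i_j$ is independent of $Y$. Conditioning on the other spikes and using the chain rule gives
$$\mathrm{KL}(P_j^0\|P_j^1)\le\frac{B^2}{2M}\,\mathbb E_{P_j^0}\sum_t\|(a_t)_{\text{block }j}\|_2^2\le\frac{5B^2}{M}\,\mathbb E\sum_t\|(a_t)_{\text{block }j}\|_2^2.$$
The average over $j$ is at most $5B^2m/n_0\le0.005$. By Pinsker's inequality, the average total variation distance is at most $0.05$. The average of $P_j^0(i_j\in Q')$ is at most $10\,\mathbb E|Q'|/n_0\le0.05$.

Call block $j$ *missed* if its spike is present, $|w_{i_j}|\le B/4$, and $i_j\notin Q'$. The expected fraction of blocks that are not missed is at most $0.1+0.01+0.05+0.05=0.21$. So at least $k/2$ blocks are missed with probability at least $0.58$.

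**Conclusion.** With positive probability, the algorithm succeeds, (6) holds, and at least $k/2$ blocks are missed. Success gives $\|x-\hat x\|_p^p\le(1+3\varepsilon)\|w_U\|_p^p$.

It follows that $\|\hat x_U\|_p^p\le Cn_0$. So $|Q|\le k+Cn_0/B^p\le n_0/200$, and $Q'=Q$. Therefore
$$\frac K2\Big(\frac{C_*}4\Big)^p=\frac k2\Big(\frac B4\Big)^p\le\sum_{i\notin U}|x_i-\hat x_i|^p\le3\varepsilon\|w\|_p^p-\sum_{i\in U}f_i\le CK.$$
This is a contradiction for large $C_*$. ∎

## 5. Proof of Theorem 3

By Theorems 1 and 2, it remains to show that $m_0:=m_2(n,k,1)=\Omega(T(k))$. Theorem 2 gives $m_0=\Omega(k)$, so it suffices to show that $m_0+3k=\Omega(T(k))$.

### 5.1 The instance

Take $k$ blocks of $N=\lfloor n/k\rfloor$ coordinates, and let
$$x=w+\mu\sum_{j=1}^kv_je_{I_j},\qquad\mu=10^4\sqrt N.$$
Here $I_j$ is uniform in block $j$, $v_j\sim N(0,1)$, and all variables are independent.

In each block, guess a position where $|\hat x|$ is largest. Call the block *located* if the guess is $I_j$. A block that is not located contributes at least $\mu^2v_j^2/2$ to $\|\hat x-(x-w)\|_2^2$. On success, this squared norm is at most $9\|w\|_2^2$.

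With probability at least $0.95$, we have $\|w\|_2^2\le100kN$ and at most $k/4$ of the $|v_j|$ are below $0.01$. Hence at least $k/2$ blocks are located with probability at least $0.6$.

Append measurements of the $k$ guessed coordinates. Let $k'$ be the power of two in $[k,2k)$. Pad the total number $m$ of measurements to a multiple of $k'$, so that $k\le m\le m_0+3k$. Since $T(k)=O(kN)$, we may assume $m\le kN$, and so all rows can be taken orthonormal. Then
$$Y_t=\sum_jA_{tj}v_j+g_t,\qquad A_{tj}=\mu\,a_t(I_j).$$

For $0\le t\le m$ define
$$c_{t,j}=(e_j,A_{1j},\dots,A_{tj})\in\mathbb R^{k+t},\qquad H_{t,j}=\ln(k\|c_{t,j}\|_2),$$
$$d_t(j\mid J)=\operatorname{dist}\big(c_{t,j},\operatorname{span}\{c_{t,i}:i\in J\}\big)\qquad(j\notin J).$$
Both $H_{t,j}$ and $d_t(j\mid J)$ are nondecreasing in $t$, and $d_t(j\mid J)$ is nonincreasing in $J$. Also $0\le\ln d_t(j\mid J)\le H_{t,j}$.

For a located block, $e_{I_j}$ lies in the span of the rows, so $H_{m,j}\ge\ln\mu$.

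### 5.2 An information inequality

**Lemma 8.** There is $b_0=\Theta(m^2)$ such that, with probability at least $0.9$, the following holds simultaneously for all $(t_1,\dots,t_k)\in\{0,\dots,m\}^k$. With $J_s=\{j:t_j\le s\}$,
$$\sum_jH_{t_j,j}\le b_0+\sum_{s=1}^m\max_{j\notin J_s}\ln d_s(j\mid J_s).\tag{8}$$
An empty maximum is zero.

*Proof.* For $J\subseteq[k]$, let $\Gamma_{s,J}=\mathrm{Id}+A_{\le s,J}A_{\le s,J}^{\mathsf T}$. Let $\eta_{s,J}$ and $\sigma_{s,J}^2$ be the conditional mean and variance of the last coordinate of $N(0,\Gamma_{s,J})$, given that the earlier coordinates equal $Y_{<s}$. These depend only on $Y_{<s}$ and $(I_j)_{j\in J}$. Since $\sigma_{s,J}^{-2}=(\Gamma_{s,J}^{-1})_{ss}$, we have $\sigma_{s,J}\le\sigma_{s,[k]}$.

Under the true law $\mathbb P$, given $I$ and $Y_{<s}$, the variable $Y_s$ is $N(\eta_{s,[k]},\sigma_{s,[k]}^2)$. Adaptivity does not change this, because $A_{\le s}$ is determined by $I$ and $Y_{<s}$.

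Fix $(t_j)$. Define a second law $\mathbb Q$ on $(I,Y)$ by taking $I$ uniform and making the variables
$$\xi_s=(Y_s-\eta_{s,J_s})/\sigma_{s,J_s}$$
independent standard Cauchy variables, independent of $I$.

Under $\mathbb Q$, the position $I_j$ can be drawn at time $t_j$, after $a_1,\dots,a_{t_j}$ are determined. The conditional mean of $\|c_{t_j,j}\|_2^2$ is then at most $1+m\mu^2/N$. Hence
$$\mathbb E_{\mathbb P}\Big[\frac{d\mathbb Q}{d\mathbb P}\prod_j\|c_{t_j,j}\|_2^2\Big]\le(1+10^8m)^k.$$
By Markov's inequality and a union bound, with probability $0.95$ every choice of $(t_j)$ satisfies
$$\prod_j\|c_{t_j,j}\|_2^2\le20(m+1)^k(1+10^8m)^k\,\frac{d\mathbb P}{d\mathbb Q}.\tag{9}$$

Comparing the Gaussian and Cauchy densities gives $d\mathbb P/d\mathbb Q\le\prod_s2(1+\xi_s^2)$. With $J=J_s$,
$$\xi_s^2\le Y_{\le s}^{\mathsf T}\Gamma_{s,J}^{-1}Y_{\le s}=\min_u\big(\|u\|_2^2+\|Y_{\le s}-A_{\le s,J}u\|_2^2\big).$$
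The right side is the squared distance from $(0,Y_{\le s})$ to $\operatorname{span}\{c_{s,j}:j\in J\}$. Moreover,
$$(0,Y_{\le s})=\sum_jv_jc_{s,j}+(-v,g_{\le s}).$$
With probability $0.95$ we have $\|v\|_2^2+\|g\|_2^2\le40m$. On that event, for every choice of $(t_j)$,
$$|\xi_s|\le13m\exp\Big(\max_{j\notin J_s}\ln d_s(j\mid J_s)\Big).$$
Substitute into (9) and take logarithms. ∎

Fix an outcome for which (8) holds and at least $k/2$ blocks are located. The rest of the proof concerns only the resulting fixed matrix $A$.

### 5.3 A rank argument

**Lemma 9.** There is $Z\subseteq[k]$ with at least $k/4$ located blocks outside $Z$ and the following property. Write $\beta_{t,j}=\ln d_t(j\mid Z)$. For each $j\notin Z$, the integer interval $(0,m]$ can be partitioned into *pieces* of length at most $k'$ such that

* every piece $(t,t']$ of length greater than one satisfies $\beta_{t',j}\le H_{t,j}$;
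* the total number of pieces, over all $j\notin Z$, is $O(m\log(2k))$.

*Proof.* Fix $t<t'$ and any set $Z$. We claim that at most $t'-t$ indices $j\in Z$ satisfy
$$\ln d_{t'}(j\mid Z\setminus\{j\})>H_{t,j}.\tag{10}$$
Otherwise some nonzero $u$ supported on such indices has $\sum_iu_iA_{si}=0$ for all $t<s\le t'$. For the index $j$ maximizing $|u_j|\,\|c_{t,j}\|_2$,
$$|u_j|\,d_{t'}(j\mid Z\setminus\{j\})\le\Big\|\sum_iu_ic_{t',i}\Big\|_2=\Big\|\sum_iu_ic_{t,i}\Big\|_2\le k|u_j|\,\|c_{t,j}\|_2.$$
This contradicts (10).

Now choose $Z$ uniformly at random. Condition (10) is independent of whether $j\in Z$. So the expected number of $j\notin Z$ satisfying (10) is also at most $t'-t$. This exchange is the idea of the sampling lemma of Gärtner and Welzl [GW].

For each $j\notin Z$, start with consecutive intervals of length $k'$. Repeatedly bisect any interval of length greater than one that satisfies (10). At each dyadic length, the expected number of bisections over all $j$ is at most $m$. So the expected number of pieces is at most $m(1+\log k')$.

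With probability at least $2/3$, the number of pieces is at most three times this bound. With probability at least $1/2$, at least half of the located blocks lie outside $Z$. Some $Z$ has both properties. ∎

### 5.4 Counting the pieces

Put $\rho=m/k\ge1$ and $\Lambda=\log((\ln\mu)/b_0)$. We bound $\Lambda$ in two ways.

**First bound.** Fix $j\notin Z$ and put $B_t=b_0+\sum_{s=1}^t\beta_{s,j}$. For $t<m$, apply (8) with $t_j=t+1$ and all other times zero. This gives $H_{t+1,j}\le B_t$.

On a piece $(t,t']$, every $\beta_{s,j}$ is at most $H_{t+1,j}$. Hence $B_{t'}\le(1+k')B_t\le2kB_t$. A located block has $B_m\ge\ln\mu$, so it has at least $\Lambda/\log(2k)$ pieces. Lemma 9 now gives
$$\Lambda\le C\rho\log^2(2k).\tag{11}$$

**Second bound.** Put $b_\ell=(32\rho)^\ell b_0$ for integers $\ell\ge0$. For $j\notin Z$, let $t_j(\ell)$ be the first $t$ with $\beta_{t,j}>b_\ell$, or $m$ if there is none. Apply (8) with these times, and with time zero on $Z$. Every maximum in (8) is at most $b_\ell$, so
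$$\sum_{j\notin Z}H_{t_j(\ell),j}\le2mb_\ell.$$
Thus at most $k/16$ indices $j\notin Z$ have $H_{t_j(\ell),j}>b_{\ell+1}$.

Suppose $b_{\ell+2}<\ln\mu$. Then at least $k/8$ located blocks $j\notin Z$ satisfy both
$$H_{t_j(\ell),j}\le b_{\ell+1}\qquad\text{and}\qquad H_{t_j(\ell+1),j}\le b_{\ell+2}.$$
The second inequality forces $t_j(\ell+1)<m$. Therefore
$$\beta_{t_j(\ell+1),j}>b_{\ell+1}\ge H_{t_j(\ell),j}.\tag{12}$$

In particular, the interval $(t_j(\ell),t_j(\ell+1)]$ is nonempty. It must contain the right endpoint of a piece of $j$. Otherwise it would lie inside a piece $(t,t']$ of length greater than one, and $\beta_{t',j}\le H_{t,j}$ would contradict (12).

For fixed $j$, these intervals are disjoint as $\ell$ varies. So there are at least $(k/8)(\Lambda/\log(32\rho)-2)$ pieces in total. Lemma 9 gives
$$\Lambda\le C\rho\log(2k)\log(2\rho).\tag{13}$$

**Conclusion.** We have $L\le\Lambda+O(\log(2m))$ and $\log(2m)=O(\rho\log(2k))$. Combining (11) and (13),
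$$L\le C\rho\,\log(2k)\,\log(2\min\{k,\rho\}).$$
By definition (1), $R(k)=O(\rho)$. Hence $m_0+3k\ge m=\Omega(T(k))$, which proves Theorem 3. ∎

## References

* [ACD] E. Arias-Castro, E. Candès, M. Davenport. On the fundamental limits of adaptive sensing. *IEEE Trans. Inform. Theory*, 2013.
* [Cov] T. Cover. Broadcast channels. *IEEE Trans. Inform. Theory*, 1972.
* [GW] B. Gärtner, E. Welzl. A simple sampling lemma: analysis and applications in geometric optimization. *Discrete Comput. Geom.*, 2001.
* [IPW] P. Indyk, E. Price, D. Woodruff. On the power of adaptivity in sparse recovery. FOCS 2011. arXiv:1110.3850.
* [KP] A. Kamath, E. Price. Adaptive sparse recovery with limited adaptivity. SODA 2019.
* [KW] R. Kunsch, M. Wnuk. Adaptive and non-adaptive randomized approximation of high-dimensional vectors. arXiv:2410.23067.
* [NSWZ] V. Nakos, X. Shi, D. Woodruff, H. Zhang. Improved algorithms for adaptive compressed sensing. ICALP 2018. arXiv:1804.09673.
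* [PW11] E. Price, D. Woodruff. $(1+\epsilon)$-approximate sparse recovery. FOCS 2011. arXiv:1110.4414.
* [PW13] E. Price, D. Woodruff. Lower bounds for adaptive sparse recovery. SODA 2013. arXiv:1205.3518.
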